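\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\A}{\mathcal A}
\newcommand{\Seg}{\mathcal S}

\begin{document}

\title[Equilibrium Measures for H\'enon Attractors]
{Equilibrium Measures for H\'enon Attractors at All Temperatures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{37D25, 37D35, 37D45, 37E30}

\begin{abstract}
We construct a thermodynamic formalism at all temperatures for strange attractors of the H\'enon family. For every sufficiently small nonzero Jacobian we find a set of parameters of positive Lebesgue measure for which the potential $\varphi_t=-t\log J^u$ has a unique equilibrium measure for every real $t$, in the class of all invariant Borel probability measures on the attractor. These measures are Bernoulli, have exponential decay of correlations and satisfy the central limit theorem. The pressure function is real analytic on the whole line. This solves, for H\'enon attractors, a problem that Pesin and Senti posed for unimodal maps. The proof includes a self-contained parameter exclusion which forces every critical orbit to expand at more than twice the smallest Lyapunov exponent.
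\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the thermodynamics of the H\'enon family
\[
T(x,y)=T_a(x,y)=(a-x^2+by,\ \pm bx)
\]
with $b>0$ small. A linear change of variables brings it to the usual form $(1-ax^2+y,\pm b^2x)$. For the parameters we consider, $T$ maps a rectangle $D$ into its interior, and the \emph{attractor} is $\Omega=\bigcap_{n\ge0}T^n(D)$. Let $\lambda(\mu)$ be the average upper Lyapunov exponent of an invariant measure $\mu$. It is the integral of $\log J^u$, where $J^u=\|DT|E^u\|$. An \emph{equilibrium measure} for $\varphi_t=-t\log J^u$ is one that attains the \emph{pressure}
\begin{equation}\label{sup}
P(t)=\sup_\mu\{h_\mu(T)-t\lambda(\mu)\},
\end{equation}
the supremum being over all invariant Borel probability measures on $\Omega$. Tangencies make $\varphi_t$ discontinuous, so even the existence of such a measure is in doubt.

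Pesin and Senti \cite{PS} studied the analogous problem for unimodal maps by means of inducing schemes. They obtained unique equilibrium measures for $t$ in a neighborhood of $[0,1]$. They then asked whether, for a set of parameters of positive Lebesgue measure, uniqueness holds for \emph{every} real $t$ and the pressure is real analytic. In dimension one the pressure is now known to be analytic between two possibly infinite transition points \cite{IT,PR}. The Collet--Eckmann condition does not remove the transition at large $t$ \cite{CR}; see also \cite{MS}.

Much less is known in dimension two. Strange attractors exist for a positive measure set of parameters \cite{BC,MV,WY}. They carry an exponentially mixing SRB measure \cite{BY1,BY2}, which corresponds to $t=1$. Berger \cite{Be} proved uniqueness at $t=0$ for strongly regular parameters, and recorded the question of Pesin, Senti and Zhang about the other values of $t$. Ranges of $t$ have been treated at the first bifurcation parameter, where there is no attractor \cite{ST,PSZ,Ta}. For general surface diffeomorphisms, Buzzi, Crovisier and Sarig proved uniqueness on a homoclinic class \cite{BCS1} and developed the theory of strong positive recurrence \cite{BCS3}; see also \cite{LuY}. The entropy estimate \cite{BCS2} used there to verify this property gives a gap for $\varphi_t$ only when $P(t)>0$. It does not reach $t\ge1$.

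Our main result, Theorem~\ref{main}, solves the problem of Pesin and Senti for H\'enon attractors. \emph{For every small $b$ there is a set of parameters $a$, of Lebesgue measure bounded below independently of $b$, such that $\varphi_t$ has a unique equilibrium measure for every $t\in\mathbb R$, this measure is exponentially mixing, and $P$ is real analytic on $\mathbb R$.} As a consequence, every exponent strictly between the extreme ones is carried by a unique measure of largest entropy.

The obstruction to be overcome is the one identified in \cite{MS,CR}. An orbit that passes very near a fold follows a critical orbit for a long time, and gains only half of the expansion of that orbit. At low temperature such excursions can dominate the pressure. They cannot do so if all critical orbits expand at more than twice the rate of some horseshoe. The existing constructions of strange attractors do not provide this, because the rate they guarantee on critical orbits is limited by the weakest expansion of the unperturbed map.

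In the first part we therefore carry out a new parameter exclusion. We perturb a quadratic map that has a cycle with exponent below $0.3\log2$, and we make all critical orbits expand at the rate $0.9\log 2$, up to a small loss. Approximate critical points, bound periods and long stable leaves are ideas of Benedicks and Carleson \cite{BC}, developed in \cite{MV,WY}. We define critical points by finite-time conditions on one tangent vector, in the spirit of \cite{PRH}. We estimate the excluded parameters by combining partition sums with Yomdin's theorem. No result on H\'enon attractors is assumed.

In the second part we show that long excursions cost a definite amount of free energy, for every $t$. We also show that all ergodic measures are homoclinically related. These two facts give strong positive recurrence, and the theorem follows from \cite{BCS3}. The comparison of an orbit's entropy and expansion on good and bad time intervals is inspired by \cite{BCS2}.

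We do not treat every Benedicks--Carleson or strongly regular parameter, and the following question remains.

\emph{Is there also a set of H\'enon parameters of positive Lebesgue measure whose strange attractors do have a phase transition at some $t>1$?}

{\bf Structure of the paper.} In Section~\ref{base} we choose the quadratic map to be perturbed. Section~\ref{local} describes unstable curves and critical points. Section~\ref{inducing} divides orbits into free stretches and bound periods. Section~\ref{deviations} contains a large deviation estimate, which is used in Section~\ref{exclusion} to select the parameters. In Section~\ref{hyperbolicity} we study the invariant measures, and in Section~\ref{gap} we prove the pressure gap. The main theorem is stated in full and proved in Section~\ref{equilibrium}.

\vskip.3in\noindent
{\bf Part I: Critical Orbits and the Choice of Parameters.}

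\section{The Unperturbed Map}\label{base}

From now on all logarithms, including those in entropies and exponents, are taken to base $2$. This only rescales $P$.

\subsection{A quadratic map with a weak cycle}
Let $f_a(x)=a-x^2$. Its \emph{core} is $[f_a^2(0),f_a(0)]$, and $\alpha$ denotes its positive fixed point. Call $a\in(1,2]$ \emph{finite} if $0$ is strictly preperiodic. For finite $a$ the following facts are classical \cite{dMvS,PR}. The exponents of invariant measures are bounded away from zero. There is a unique absolutely continuous invariant probability measure $\mu_a$, and its exponent $\Lambda(a)$ equals its entropy. Transversality also holds \cite{Ts}:
\begin{equation}\label{trans}
A(a):=\sum_{i\ge0}\frac1{Df_a^i(a)}\ne0 .
\end{equation}

\begin{proposition}\label{basemap}
There are finite parameters $a^*<2$, arbitrarily close to $2$, for which $f=f_{a^*}$ satisfies the following conditions:
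\begin{enumerate}
\item[(H1)] $f$ is topologically exact on its core, the orbit of $0$ lands on $\alpha$, and $|f'(\alpha)|>2^{0.9}$;
\item[(H2)] $\Lambda(a^*)>0.9$;
\item[(H3)] $f$ has a cycle in its core with exponent less than $0.3$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $a$ be finite, with $f_a$ exact on its core, and let $O$ be the cycle on which $0$ lands. We make three observations.

(i) \emph{If finite parameters $a_k\to a$ have postcritical sets avoiding a fixed neighborhood of $0$, then $\Lambda(a_k)\to\Lambda(a)$.} By the Koebe principle the densities of $\mu_{a_k}$ are uniformly bounded near $0$. So along a subsequence with $\mu_{a_k}\to\mu$, the exponents converge to that of $\mu$. By upper semicontinuity of entropy \cite{N}, the entropy of $\mu$ is at least its exponent. Ruelle's inequality and Ledrappier's theorem \cite{Le} give $\mu=\mu_a$.

(ii) \emph{For any cycle $O'\ne O$ in the core there are $a_k<2$ as in} (i) \emph{for which $0$ lands on the continuation of $O'$.} Take a preimage of $O'$ close to $O$. Its orbit misses $0$. Pull it back along $O$ to get points $y_k$ converging to a point $f_a^m(0)\in O$. These points have continuations $y_k(a')$ on a common neighborhood of $a$. By \eqref{trans} the equations $f_{a'}^m(0)=y_k(a')$ have solutions $a_k\to a$. We have $a_k<2$, since the critical orbit escapes for $a'>2$.

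(iii) \emph{There are cycles with exponents tending to half the exponent of $O$.} Let $\varrho>0$ be the multiplier of $O$ over two periods. Take a preimage of $0$ near $O$, on the side covered by the fold. Pull it back $2k$ times around $O$, and then along the critical orbit to a point $x_k$ with $|x_k|\asymp\varrho^{-k/2}$. The corresponding branch maps a small interval around $x_k$ onto a fixed neighborhood of $0$, with derivative $\asymp|x_k|\varrho^k\asymp\varrho^{k/2}$. Its fixed point is the required periodic point.

If $\Lambda(a)>1/2$, then $f_a$ is not renormalizable and hence is exact on its core. We have $\Lambda(2)=1$, and $|f_a'(\alpha)|\to2$ as $a\to2$. By (i) and (ii) there is $a_1$ near $2$, with $\Lambda(a_1)>0.99$, for which $0$ lands on $\alpha$. By (iii) it has a cycle $O_1$ with exponent less than $0.51$. Next choose $a_2$ near $a_1$, with $\Lambda(a_2)>0.98$, for which $0$ lands on $O_1$. It has a cycle with exponent less than $0.26$. Finally choose $a^*$ near $a_2$ for which $0$ lands on $\alpha$.
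\end{proof}

Fix such an $a^*$, and let $-x_*$ be the negative fixed point of $f$. Choose $a^*<\ell<\ell'<x_*$ with $\ell'^2-a^*<\ell$, and put
\[
D=[-\ell,\ell]\times[-1,1],\qquad D'=[-\ell',\ell']\times[-2,2].
\]
For $(a,b)$ near $(a^*,0)$ we have $T(D')\subset\operatorname{int}D$ and $|\det DT|=b^2$. Moreover $\|DT\|\le5$ on a complex neighborhood of $D'$.

\subsection{Partition sums}
A \emph{pair} $(z,v)$ is a point and a nonzero tangent vector. We write $z_k=(x_k,y_k)=T^kz$ and $v_k=DT^k(z)v=(v_k^x,v_k^y)$, and we put $e_1=(1,0)$. A \emph{segment} of length $m$ is a sequence $(z_k,v_k)_{0\le k\le m}$. Its \emph{weight} is $(|v_0|/|v_m|)^t$.

An \emph{$r$-cell} is a set of segments of equal length whose points, for any two of them, are $r$-close at every time. For a family $\Seg$ of segments of length $m$, cover $\Seg$ by $r$-cells and add up the suprema of the weights of the members of $\Seg$ in each cell. Let $Z_t(\Seg)$ be the infimum of these sums. It is subadditive under unions and submultiplicative under concatenation.

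A pair is \emph{horizontal} if $|y|\le2b$ and $|v^y|\le\sqrt b\,|v^x|$. Given $\delta>0$, a \emph{free stretch} is a segment that starts with a horizontal pair and has $|x_k|\ge\delta$ for $0\le k<m$. Put $\pi_t=-0.9(t-1)$.

\begin{lemma}\label{free}
There are $c,C,h_0>0$, $\lambda_0\in(0,0.2]$ and $\gamma\in(0,1/4)$, depending only on $f$, with the following property. Given $\theta,r>0$ there is $B$, and given also a small $\delta$ there is $B_\delta$, such that for $(a,b)$ close enough to $(a^*,0)$:
\begin{enumerate}
\item[1.] $\|DT^k\|\le C2^{1.1k}$ on $D'$;
\item[2.] $P(t)\ge\max\{h_0-0.3t,\ h_0-0.9t\}$ for all $t$;
\item[3.] the pairs of a free stretch are horizontal, $|v_m|\ge B_\delta^{-1}2^{\lambda_0m}|v_0|$, and the free stretches of length $m$ have $Z_t\le B_\delta2^{(\pi_t+2\theta)m}$ for $t\in\{1,1+\gamma\}$;
\item[4.] for free stretches with $|x_m|<\delta$, these bounds hold with $c$ in place of $B_\delta^{-1}$ and $B$ in place of $B_\delta$.
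\end{enumerate}
\end{lemma}

\begin{proof}
In the metric $|dx|/\sqrt{x_*^2-x^2}$ the derivative of $f$ has modulus $2|x|/\sqrt{x^2+x_*-a^*}\le2$. So $|Df^k|\le C2^k$ on $[-\ell',\ell']$. Statement 1 follows by cutting orbits into blocks of a fixed large length.

By (H3) and exactness, $f$ has an expanding Cantor set carrying a measure of positive entropy and exponent less than $0.3$. By (H2) and Katok's approximation theorem \cite{PR}, it has one with exponent greater than $0.9$. Both continue to horseshoes of $T$. This gives Statement 2.

The geometric pressure $P_f$ of $f$ on its core is analytic near $1$, with $P_f(1)=0$ and $P_f'(1)=-\Lambda(a^*)$. It is also the growth rate of $\sum_{f^my=0}|Df^m(y)|^{-t}$; see \cite{PR}. Choose $\gamma$ with $P_f(1+\gamma)<-0.9\gamma$. Let $[-2r_*,2r_*]$ miss the postcritical set. Its pullbacks are diffeomorphic and shrink exponentially, and the pullbacks of $[-r_*,r_*]$ have bounded distortion. Hence the segments of $f$ that end in $[-r_*,r_*]$ satisfy the bounds of Statement 4, with $2\lambda_0$ and $\theta$ in place of $\lambda_0$ and $2\theta$, if $\lambda_0$ is small. On the compact set of orbits avoiding $(-\delta/2,\delta/2)$ the function $\log|f'|$ is continuous. There the variational principle and the lower bound on exponents give the bounds of Statement 3, with the same improvement.

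For $T$, horizontality is preserved where $|x|\ge\delta$, and a horizontal vector is stretched there by $2|x|(1+O(\sqrt b/\delta))$. Cutting into blocks of a large length depending on $\delta$ transfers Statement 3 to $T$, using half of the improvement. The other half absorbs the constant $B_\delta$ when $m$ exceeds some $m(\delta)$, which proves Statement 4 for those $m$. For $m\le m(\delta)$ it follows from the bound for $f$ by continuity.
\end{proof}

We use Yomdin's theorem \cite{Y,Gr} in the following form.
\begin{enumerate}
\item[(Y)] For every $\theta>0$ there are $r>0$ and $k_0,B$, uniform in $(a,b)$, with the following property. Let $\sigma:[-1,1]\to D$ have derivatives of orders $1,\dots,k_0$ bounded by $1$. Then the set of $s$ for which the orbit of $\sigma(s)$ lies in a given $r$-cell of length $m$ is covered by the images of at most $B2^{\theta m}$ maps $\psi:[0,1]\to[-1,1]$, such that the first two derivatives of $T^m\circ\sigma\circ\psi$ are bounded by $1$.
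\end{enumerate}
A curve on $[0,1]$ with two derivatives bounded by $1$ has length at most $C\sqrt d$ inside any ball of radius $d$, as one sees by cutting $[0,1]$ into intervals of length $\sqrt d$. Now let $\sigma$ have $|\sigma'|\ge1/Q$ and its first $k_0$ derivatives bounded by $Q$. Let $E$ be a set of parameters $s$ such that the segments of length $m$ of $(\sigma(s),\sigma'(s))$ belong to $\Seg$ and end in a ball of radius $d$. Changing variables in each cell, we get
\begin{equation}\label{yom}
\Leb(E)\le B_Q\,2^{\theta m}\min\{1,\sqrt d\}\,Z_1(\Seg).
\end{equation}

\section{Unstable Curves and Critical Points}\label{local}

\subsection{The order of the constants}
The constants $c,C,c_i,C_1$ are determined by $f$ alone. Next comes $H$, fixed in Section~\ref{inducing} in terms of them. Then come a large $K$, which may depend on $H$, and a small $\rho$, which may depend on $K$. The values of $c,C,K$ may change from line to line. We put
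\begin{gather*}
L=\lceil6\log(1/\rho)\rceil,\qquad\kappa=10^{-3},\qquad\eta=10^{-5},\qquad\eta'=\kappa\eta/2,\\
\theta=\min\{h_0/4,\ \gamma\eta'/(200L)\}.
\end{gather*}
We take $r$ from (Y), and an integer $M\ge L$ with $\rho^{-1/M}\le2^\theta$. The letter $B$ denotes constants depending on the choices made so far. Then we choose $\delta$ small, and $B_\delta$ may also depend on $\delta$. Then we choose a large integer $n_0$. Last, $b$ is taken small enough. In particular $\beta:=5b^{1/(2M)}$ is as small as we wish.

\subsection{Two elementary estimates}

\begin{lemma}\label{linear}
Let $w_k,u_k$ be tangent orbits along one orbit in $D'$, with $|w_0|=1$. Write $u_k=q_kw_k+u_k^\perp$ with $u_k^\perp\perp w_k$. Then
\begin{equation}\label{proj}
|u_k^\perp|=b^{2k}|u_0^\perp|/|w_k|,\qquad|q_{k+1}-q_k|\le5|u_k^\perp|/|w_{k+1}|.
\end{equation}
If $|w_k|\ge\vartheta2^{-k}$ for $0\le k\le m$, then $\|DT^m\|\le C\vartheta^{-2}|w_m|$. If this holds for all $k$, there is a unit vector $e$ with $|DT^ke|\le C\vartheta^{-2}(20b^2)^k$ for all $k\ge0$.
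\end{lemma}

\begin{proof}
The first formula expresses $|\det DT^k|=b^{2k}$. The second follows by applying $DT$ to the decomposition of $u_k$. Under the assumption on $w_k$, they give $|q_{k+1}-q_k|\le C\vartheta^{-2}(4b^2)^k|u_0|$, and the norm bound follows. For the last claim take a unit $u_0\perp w_0$ and normalize $u_0-q_\infty w_0$.
\end{proof}

\begin{lemma}\label{perturb}
Let $(z_k)_{0\le k\le m}$ be an orbit of $T_a$ in $D'$, and let $z_k+\Delta_k$ be a complex orbit of $T_{a+\omega}$. Define $\Delta_0^0=\Delta_0$ and $\Delta^0_{k+1}=DT(z_k)\Delta_k^0+\omega e_1$. If $|\Delta_k^0|\le R_k:=R2^{-0.8(m-k)}$ for all $k$ and $R\le c$, then $|\Delta_k-\Delta_k^0|\le CR_k^2$.
\end{lemma}

\begin{proof}
We have $\Delta_{k+1}=DT(z_k)\Delta_k+(\omega-(\Delta_k^x)^2)e_1$. By induction and Lemma~\ref{free},
\[
|\Delta_k-\Delta_k^0|\le\sum_{i<k}C2^{1.1(k-i)}(2R_i)^2\le CR_k^2\le R_k.\qedhere
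\]
\end{proof}

\subsection{Unstable curves}
A pair is \emph{$(j,H')$-unstable} if $z_{-j}\in D'$ and
\begin{equation}\label{unst}
|v_{-i}|\le H'^{\,i}|v|\qquad(1\le i\le j).
\end{equation}
Its \emph{$j$-curve} is the image under $T^j$ of the line through $z_{-j}$ in the direction $v_{-j}$.

\begin{lemma}\label{curves}
Let $(z,v)$ be $(j,H')$-unstable, with $H\le H'\le4H$.
\begin{enumerate}
\item[1.] Near $z$ its $j$-curve is a graph $\Gamma(s)=(x+s,g(s))$, $|s|\le\rho^{j/4}$, with $|g'|,|g''|\le Kb$. The pair $(\Gamma(s),\Gamma'(s))$ satisfies \eqref{unst} with $2H'$, and $|T^{-j}\Gamma(s)-z_{-j}|\le K^j|s|$.
\item[2.] Let $(z',v')$ be $(j,4H)$-unstable with $|z'_{-j}-z_{-j}|\le\rho^{j/2}$, and put $s=x'-x$. Then $|s|\le\rho^{j/4}$. Both $|z'-\Gamma(s)|$ and the angle between the lines of $v'$ and $\Gamma'(s)$ are at most $K^jb^j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $|v|=1$, and let $\nu$ be a unit normal to $v_{-j}$. For $|s_1|,|s_2|\le\rho^{j/5}$ and $0\le i\le j$ put
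\[
\Psi_{-i}(s_1,s_2)=T^{j-i}(z_{-j}+s_1v_{-j}+s_2\nu).
\]
Primes denote derivatives in $s_1$. We have $|\Psi'_{-i}-v_{-i}|\le K^j\rho^{j/5}\le1/10$. So $\Psi_0'$ satisfies \eqref{unst} with $2H'$, and its slope is at most $Kb$. The quantities $d_k=|\det(\Psi_k',\Psi_k'')|$ satisfy $d_{-j}=0$ and $d_{k+1}\le b^2d_k+2b|\Psi_k'|^3$. Hence $d_0\le Kb$. For each $|s_2|\le\rho^{j/2}$ the curve $\Psi_0(\cdot,s_2)$ therefore contains a graph $g_{s_2}$ as in Statement 1. The case $s_2=0$ proves that statement.

The Jacobian of $\Psi_0$ is at most $K^jb^{2j}$, so $|g_{s_2}-g_0|\le K^jb^{2j}$. The second derivatives are bounded, so $|g'_{s_2}-g_0'|\le K^jb^j$. The point $z'$ lies on one of these graphs, with $|s|\le5^j\rho^{j/2}$. Both $v'$ and the tangent to that graph at $z'$ grow by at most $K^j$ under $DT^{-j}$. By the determinant, their angle is at most $K^jb^{2j}$.
\end{proof}

\subsection{Critical points and the growth condition}
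A point $\zeta$ is \emph{$j$-critical} if it has a unit tangent vector $\tau$ such that $(\zeta,\tau)$ is $(j,2H)$-unstable and
\[
|\tau_i|\le b^{i/2}\qquad(1\le i\le j).
\]
Such a point lies in the strip $|x|\le\sqrt b$ and is $j'$-critical for all $1\le j'\le j$. Also $|\tau_i|\le\beta^i$ for $i\le Mj$. For $k\ge1$ we put
\[
w_k=DT^{k-1}(\zeta_1)e_1,\qquad W_k=\max_{1\le i\le k}2^{0.8(k-i)}|w_i|.
\]
Thus $W_1=1$, $2^{0.8}W_k\le W_{k+1}\le5W_k$ and $W_k\le C2^{1.1k}$.

Let $I_0$ be the interval of radius $c_0/|Df^{n_0-1}(a^*)|$ centered at $a^*$. By (H1), if $c_0$ is small, then for $a\in I_0$ the critical orbit of $f_a$ follows that of $f$ with small distortion up to time $n_0$. Since $b$ is chosen after $n_0$, every critical point has $|w_k|$ within a factor $2$ of $|Df^{k-1}(a^*)|$ for $k\le n_0$. So for some $c_1\le1$,
\begin{equation}\label{start}
|w_k|\ge c_12^{0.9(k-i)}|w_i|\qquad(1\le i\le k\le n_0).
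\end{equation}
For $n>n_0$ we impose the condition
\begin{enumerate}
\item[(E$_n$)] $|w_n|\ge2^{0.9(n-i)-\eta'n}|w_i|$ whenever $\max\{n_0,(1-\kappa)n\}\le i\le n$.
\end{enumerate}
Put $\A_{n_0}=I_0$. Let $\A_n$ be the set of $a\in\A_{n-1}$ for which every $\lceil n/M\rceil$-critical point satisfies (E$_n$). These sets are semialgebraic. Put $\A=\bigcap_n\A_n$.

Let $a\in\A_n$, let $\zeta$ be $j$-critical, and let $m\le\min\{n,Mj\}$. Then $\zeta$ satisfies (E$_k$) for $n_0<k\le m$. Apply these conditions along a sequence of times decreasing by the factor $1-\kappa$, and finish with \eqref{start}. The losses add up to at most $2\eta'k/\kappa=\eta k$, and we obtain the \emph{growth condition up to time $m$}:
\begin{enumerate}
\item[(G)] $|w_k|\ge c_12^{0.9(k-i)-\eta k}|w_i|$ for $1\le i\le k\le m$.
\end{enumerate}
By Lemma~\ref{linear} with $\vartheta=c_12^{-\eta i}$, it implies
\begin{equation}\label{green}
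\|DT^{k-i}(\zeta_i)\|\le C2^{2\eta i}|w_k|/|w_i|\le C2^{-i/2}|w_k|\qquad(1\le i\le k\le m).
\end{equation}

Call a time $k$ \emph{hyperbolic} for $\zeta$ if $W_k\le|w_k|/c_1$. Then
\begin{equation}\label{pliss}
\text{for each $k\le m$ there is a hyperbolic time in }[(1-20\eta)k,\ k].
\end{equation}
For $k\le n_0$ the time $k$ itself is hyperbolic. For $k>n_0$ take the $i\le k$ that maximizes $2^{-0.8i}|w_i|$. It is hyperbolic, and (G) gives $0.1(k-i)\le\eta k+\log(1/c_1)\le2\eta k$.

\subsection{The fold}

\begin{lemma}\label{fold}
There is $c_2>0$ with the following property. Let $\zeta$ be $j$-critical and satisfy \textup{(G)} up to time $m\le Mj$. Let $\Gamma(s)$, $|s|\le d$, be a graph as in Lemma~\ref{curves} that passes through $\zeta=\Gamma(0)$ and is tangent to $\tau$. Suppose $d\le\rho^{j/4}$ and $d^2W_m\le c_2$. Then $\Gamma_k=T^k\circ\Gamma$ satisfies, for $1\le k\le m$,
\begin{equation}\label{fold1}
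|\Gamma_k(s)-\zeta_k|\le2d\beta^k+2d^2W_k,\qquad|\Gamma_k'(s)|\le2\beta^k+3dW_k .
\end{equation}
If moreover $k$ is hyperbolic or $k\le j+1$, then
\begin{equation}\label{fold2}
|\Gamma_k'(s)-\Gamma_k'(0)+2sw_k|\le\tfrac12|s|\,|w_k| .
\end{equation}
\end{lemma}

\begin{proof}
Put $Y_k=\Gamma_k''(s)$, and let $x_k(s)$ be the first coordinate of $\Gamma_k(s)$. Then $|Y_1+2e_1|\le Kb$ and
\[
Y_{k+1}=DT(\zeta_k)Y_k-F_ke_1,\qquad F_k=2(x_k(s)-x_k(0))Y_k^x+2x_k'(s)^2 .
\]
Suppose $|Y_i|\le3W_i$ for all $i<k$ and all $s$. Since $|\Gamma_i'(0)|\le2\beta^i$, integration gives \eqref{fold1} at these times. Hence $|F_i|\le C(\beta^{2i}+d^2W_i^2)$. Propagate the first term by \eqref{green}, and the second by Statement 1 of Lemma~\ref{free}. Using $W_i\le2^{-0.8(k-i)}W_k$, we get
\[
|Y_k+2w_k|\le(Kb+C\beta^2)|w_k|+Cd^2W_k^2\le\tfrac1{10}|w_k|+Cd^2W_k^2 .
\]
For small $c_2$ this gives $|Y_k|\le3W_k$, which completes the induction. In both cases of the last claim $Cd^2W_k^2\le|w_k|/4$, and \eqref{fold2} follows by integration.
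\end{proof}

The next lemma shows that a rough knowledge of its past determines a critical point very precisely.

\begin{lemma}\label{cluster}
Let $a'\in\A_n$, $j\le n$ and $|a-a'|\le\rho^j$. Let $\zeta$ and $\zeta'$ be $j$-critical for $T_a$ and $T_{a'}$ respectively, with $|\zeta_{-j}-\zeta'_{-j}|\le\rho^{j/2}$. Then $T_{a'}^j(\zeta_{-j})$ lies within $K^jb^j$ of a point $\Gamma(s)$ of the $j$-curve of $\zeta'$, where
\[
|s|\le K^j(|a-a'|+b^{j/2}).
\]
In particular, for $p\le n$ the $\lceil p/M\rceil$-critical points of $T_{a'}$ lie in at most $B2^{\theta p}$ balls of radius $10^{-p}$.
\end{lemma}

\begin{proof}
The image of $(\zeta_{-j},\tau_{-j})$ under $T_{a'}^j$ is $(j,4H)$-unstable. After $j$ more steps its vector has norm at most $b^{j/2}+K^j|a-a'|$. By Lemma~\ref{curves} this pair is $K^jb^j$-close to a tangent pair of $\Gamma$ at some $|s|\le\rho^{j/4}$. So $|\Gamma_j'(s)|\le K^j(|a-a'|+b^{j/2})$. On the other hand \eqref{fold2} gives $|\Gamma_j'(s)|\ge c|s|-2b^{j/2}$. This proves the first claim.

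For the second take $a=a'$ and $j=\lceil p/M\rceil$. Cover $D'$ by $C\rho^{-j}\le B2^{\theta p}$ squares of diameter $\rho^{j/2}$, and note that $K^jb^{j/2}\le10^{-p}$.
\end{proof}

\section{The Inducing Procedure}\label{inducing}

In this section $a\in\A_n$ and $1\le J\le n/L$. If $a\in\A$ we also allow $J=\infty$.

\subsection{Bound periods}

\begin{proposition}\label{binding}
Let $(z,v)$ be $(J,H)$-unstable, with $z_{-J}\in D$ and $|x|<\delta$. Then one of two cases occurs.

In the \emph{terminal} case, $z$ lies within $2\rho^J$ of a $J$-critical point. For $J=\infty$ this means that $|v_k|\le b^{k/2}|v|$ for all $k\ge1$.

In the other case there is an integer $p\in[p_0,LJ]$, where $p_0\to\infty$ as $\delta\to0$, such that:
\begin{enumerate}
\item[(B1)] $2^{0.4p}\le|v_p|/|v|\le2^{0.6p}$;
\item[(B2)] $|v_i|\le C2^{-0.4(p-i)}|v_p|$ for $0\le i\le p$;
\item[(B3)] for some $\lceil p/M\rceil$-critical point $\zeta$ and all $0\le i\le p$,
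\[
|z_i-\zeta_i|\le C\bigl(2^{-0.4p}+2^{-0.8(p-i)}\bigr).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
For $j\le J$ let $\Gamma^j(s)$ be the $j$-curve of $(z,v)$. Say that $j$ is \emph{attained} if $\Gamma^j(s)$, with its tangent, is $j$-critical for some $|s|\le\rho^j$. The order $1$ is attained: solve $-2(x+s)+bg'(s)=0$. If all $j\le J$ are attained, we are in the terminal case; for $J=\infty$ pass to the limit. Otherwise let $j$ be attained and $j+1\le J$ not. Let $\zeta=\Gamma^j(s_0)$ be the critical point and put $d=|s_0|\le2\delta$. It satisfies (G) up to time $Lj$.

We claim that $d>\rho^{j+1}/2$. Suppose not, and consider $\Gamma^{j+1}(s)$ for $|s-s_0|\le b^{j/4}$. Let $u_k(s)$ be the orbit of its tangent vector. Let $w_k(s)$ be the orbit of the vector $e_1$ placed at its first image. By Lemma~\ref{curves} these tangent pairs are $K^jb^j$-close to those of $\Gamma^j$. So $|w_k(s)-w_k|\le K^jb^{j/4}$ for $k\le j+1$, and \eqref{fold2} gives
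\[
|u_{j+1}(s)+2(s-s_0)w_{j+1}|\le\tfrac12|s-s_0|\,|w_{j+1}|+K^jb^{j/2}.
\]
Hence the component $q_{j+1}(s)$ of $u_{j+1}(s)$ along $w_{j+1}(s)$ has opposite signs at $s=s_0\pm b^{j/4}$. Take $s$ where it vanishes. We have $|u_1^\perp|=b$ and $|w_k(s)|\ge c$. So \eqref{proj} gives $|u_k^\perp|,|q_k|\le Cb^{2k-1}$, and $|u_k|\le C5^kb^{2k-1}\le b^{k/2}$ for $k\le j+1$. Thus $j+1$ is attained, a contradiction.

Let $k_*$ be the largest integer with $d^2W_{k_*}\le c_2$. The claim gives $k_*\le Lj$, and $k_*\to\infty$ as $\delta\to0$. Let $p$ be a hyperbolic time in $[(1-20\eta)k_*,k_*]$. Then
\[
c\,5^{-21\eta p}\le d^2|w_p|\le c_2 .
\]
Since $c2^{(0.9-\eta)p}\le|w_p|\le C2^{1.1p}$, we get $c2^{0.44p}\le d|w_p|\le C2^{0.55p}$. Apply Lemma~\ref{fold} to $\Gamma^j$, recentered at $\zeta$. By \eqref{fold2}, $|v_p|/|v|\asymp d|w_p|$, which gives (B1). Statements (B2) and (B3) follow from \eqref{fold1}, since $W_i\le C2^{-0.8(p-i)}|w_p|$ and $d\le C2^{-0.4p}$. Finally $p\le Mj$, so $\zeta$ is $\lceil p/M\rceil$-critical.
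\end{proof}

We call the segment of length $p$ a \emph{bound period}. By (B2) its last pair is horizontal.

\begin{corollary}\label{count}
For each $r'>0$, the bound periods of length $p$ are covered by $B(r')2^{\theta p}$ $r'$-cells, where $B(r')$ does not depend on $\delta,n_0,b$.
\end{corollary}

\begin{proof}
By (B3) and Lemma~\ref{cluster}, each of them stays $r'/2$-close to one of $B2^{\theta p}$ orbits, except for a number of steps bounded in terms of $r'$. These steps cost a bounded factor.
\end{proof}

\subsection{Decomposition of orbits}
Call a pair \emph{$J$-admissible} if $z_{-J}\in D$ and $|v_{-i}|\le C_12^i|v|$ for $1\le i\le J$. Here $C_1\ge10/c_1$ is a constant determined by $f$ in Step 2 of Section~\ref{exclusion}. An admissible pair is horizontal.

We define its \emph{free times} inductively. Time $0$ is free. If $k$ is free and $|x_k|\ge\delta$, then $k+1$ is free. If $k$ is free and $|x_k|<\delta$, we call $k$ a \emph{return} and apply Proposition~\ref{binding} to $(z_k,v_k)$. In the terminal case we stop. Otherwise the next free time is $k+p$.

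We must check that the proposition applies. By Lemma~\ref{free}, a free stretch that ends in a return loses at most a factor $c$ relative to the rate $2^{\lambda_0}$. By (B1) each bound period makes up for this, since $p_0$ is large. With (B2) we get, for every free time $k$,
\begin{equation}\label{back}
|v_i|\le B_\delta2^{-\lambda_0(k-i)}|v_k|\qquad(0\le i\le k).
\end{equation}
If $k$ is a return, this holds with a constant $C$ depending only on $f$ in place of $B_\delta$. We set $H=2CC_1$. Then the pair at every return is $(J,H)$-unstable, as required.

Let $\Seg_m$ be the family of all segments of length $m$ between two free times of $J$-admissible pairs.

\begin{lemma}\label{sums}
For $t\in\{1,1+\gamma\}$ we have $Z_t(\Seg_m)\le B_\delta2^{(\pi_t+3\theta)m}$.
\end{lemma}

\begin{proof}
Such a segment consists of a number of cycles followed by a free stretch. Each cycle is a free stretch ending in a return, followed by a bound period. Multiply the weight of each piece of length $k$ by $2^{-(\pi_t+3\theta)k}$ and sum over $k$. By Lemma~\ref{free}, (B1) and Corollary~\ref{count}, one cycle contributes at most
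\[
\sum_{k\ge0}B2^{-\theta k}\ \sum_{p\ge p_0}B2^{(-0.4t-\pi_t)p}.
\]
Since $0.4t+\pi_t\ge1/4$, this is at most $1/2$ for small $\delta$. The last stretch contributes at most $B_\delta$. Summing the geometric series proves the lemma.
\end{proof}

\section{Large Deviations Along Curves}\label{deviations}

\begin{proposition}\label{ld}
Let $a\in\A_n$ and $1\le J\le n/L$, with $J$ finite. Let $\sigma:[-1,1]\to D$ satisfy $|\sigma'|\ge1/Q$, with its first $k_0$ derivatives bounded by $Q$. Suppose all the pairs $(\sigma(s),\sigma'(s))$ are $J$-admissible. Then the set of $s$ for which
\begin{equation}\label{drop}
|v_k|\le2^{0.9(k-i)-6LJ}|v_i|\quad\text{for some }0\le i\le k\le m
\end{equation}
has Lebesgue measure at most $B_{\delta,Q}\,2^{5\theta(m+LJ)-\gamma J}$.
\end{proposition}

\begin{proof}
First consider the points with a terminal return at a time $k\le m$. Apply Lemma~\ref{cluster} with $p=\lceil J\log(1/\rho)\rceil\le LJ$. It shows that $z_k$ lies in one of $B\rho^{-\theta J}$ balls of radius $3\rho^J$. By \eqref{yom} and Lemma~\ref{sums}, these points have measure at most
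\[
\sum_{k\le m}B_{\delta,Q}2^{4\theta k}\rho^{(1/2-\theta)J}\le B_{\delta,Q}2^{4\theta m-J}.
\]

For any other point satisfying \eqref{drop}, let $i'\le i$ and $k'\ge k$ be the nearest free times. Bound periods have length at most $LJ$, so $|v_i|\le5^{LJ}|v_{i'}|$ and $|v_{k'}|\le5^{LJ}|v_k|$. Hence $|v_{k'}|\le2^{0.9(k'-i')-J}|v_{i'}|$, and therefore
\[
\frac{|v_0|}{|v_{k'}|}\le\frac{|v_0|}{|v_{i'}|}
\Bigl(\frac{|v_{i'}|}{|v_{k'}|}\Bigr)^{1+\gamma}2^{\gamma(0.9(k'-i')-J)}.
\]
For fixed $i',k'$, Lemma~\ref{sums} shows that these segments have $Z_1\le B_\delta2^{3\theta k'-\gamma J}$. Apply \eqref{yom} and sum over $i'\le k'\le m+LJ$.
\end{proof}

\section{Exclusion of Parameters}\label{exclusion}

\begin{theorem}\label{measure}
For $n>n_0$ we have
\[
\Leb(\A_{n-1}\setminus\A_n)\le B_\delta2^{-9\theta n}\Leb(I_0).
\]
Hence, given $\varepsilon>0$, if $n_0$ is large and $b$ is small, then $\Leb(\A)\ge(1-\varepsilon)\Leb(I_0)$.
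\end{theorem}

\begin{proof}
Put $j=\lceil n/M\rceil$ and $J=\lfloor\eta'n/(12L)\rfloor$. Then $K^j$, $\rho^{-j}$ and $5^J$ are at most $2^{n/100}$, and $b^{j/2}\le2^{-3n}$.

Call $(a,\zeta)$ \emph{bad} if $a\in\A_{n-1}$ and $\zeta$ is $j$-critical and violates (E$_n$). Such a point satisfies (G) up to time $n-1$. By \eqref{pliss} it has a hyperbolic time $N$ with
\[
\max\{n_0,(1-2\kappa)n\}\le N\le\max\{n_0,(1-\kappa)n\}.
\]
Let $2^l\le|w_N|<2^{l+1}$. Then $0.89n\le l\le2n$. The \emph{class} of $(a,\zeta)$ consists of $N$, $l$, and the square containing $\zeta_{-j}$ in a grid of mesh $\rho^{j/2}/2$. There are at most $Bn^22^{\theta n}$ classes.

Fix a class, and cover $I_0$ by intervals of length $c_32^{-l}$, where $c_3$ is small. Their total length is at most $C\Leb(I_0)$, because $|w_N|\ge c_1|w_{n_0}|$. Fix one of them, $I'$, and a bad $(a,\zeta)$ of this class with $a\in I'$. It suffices to show that the bad parameters of this class fill a proportion at most $B_\delta2^{-11\theta n}$ of $I'$.

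\smallskip
{\bf Step 1: the parameter curve.} For $-j\le k\le N$ put
\[
X_k(\omega)=T_{a+\omega}^{j+k}(\zeta_{-j}),\qquad\xi_k=X_k'(0).
\]
Then $\xi_{-j}=0$ and $\xi_{k+1}=DT(\zeta_k)\xi_k+e_1$. So $|\xi_k|\le K^j$ for $k\le0$. Also
\[
|\det(\tau_{k+1},\xi_{k+1})|\le b^2|\det(\tau_k,\xi_k)|+b|\tau_k|,
\]
which gives $|\det(\tau,\xi_0)|\le Kb$. Thus $\xi_0=q\tau+\nu$ with $|q|\le K^j$ and $|\nu|\le Kb$. For $k\ge1$,
\[
\xi_k=q\tau_k+DT^k(\zeta)\nu+\sum_{i=1}^kDT^{k-i}(\zeta_i)e_1 .
\]
The first term is at most $K^j\beta^k$. By \eqref{green} the second is at most $Kb|w_k|$, and the $i$-th term of the sum is at most $C2^{-i/2}|w_k|$. So $|\xi_k|\le K^j+CW_k$. Since $N$ is hyperbolic and $l\ge0.89n$,
\begin{equation}\label{xi}
|\xi_k|\le C2^l2^{-0.8(N-k)}\qquad(-j\le k\le N).
\end{equation}
For fixed $i$, the vector $w_i$ tends to $Df^{i-1}(a^*)e_1$ as $(a,b)\to(a^*,0)$. By \eqref{green}, the $i$-th term for $k=N$ is then $w_N/Df^{i-1}(a^*)+o(|w_N|)$. For large $n_0$ and small $b$ we conclude from \eqref{trans} that
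\[
|\xi_N-A(a^*)w_N|\le\tfrac12|A(a^*)|\,|w_N|,\qquad\text{so}\quad|\xi_N|\ge c2^l.
\]
By \eqref{xi} and Lemma~\ref{perturb}, $|X_k(\omega)-\zeta_k-\omega\xi_k|\le Cc_3^2$ for complex $|\omega|\le4c_32^{-l}$. If $c_3$ is small, Cauchy's estimate gives, for $|\omega|\le2c_32^{-l}$,
\begin{equation}\label{speed}
|X_k'(\omega)|\le C2^l\quad(k\le N),\qquad|X_N'(\omega)|\ge c2^l .
\end{equation}

\smallskip
{\bf Step 2: an admissible curve.} Put $\sigma(\omega)=T_a^J(X_{N-J}(\omega))$. On the disc $|\omega|\le4c_32^{-l}$ and for $0\le i\le J$, the functions $T_a^i\circ X_{N-J}$ and $X_{N-J+i}$ differ by at most $C5^J|\omega|$. On the disc of half the radius their derivatives therefore differ by at most $C5^J\le2^{l-0.8n}$.

By \eqref{speed}, for real $\omega$ in this disc the pair $(\sigma(\omega),\sigma'(\omega))$ is $J$-admissible for $T_a$, once $C_1$ is large enough in terms of $f$. This fixes $C_1$. The rescaled curve $s\mapsto\sigma(c_32^{-l}s)$ is holomorphic and bounded for $|s|\le4$. So it satisfies the hypotheses of Proposition~\ref{ld}, with $Q\le B$.

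\smallskip
{\bf Step 3: the other critical orbits of the class.} Let $(a+\omega,\zeta')$ be bad and of the same class, with $a+\omega\in I'$. Denote its vectors by $w_k'$. By Lemma~\ref{cluster}, $X_0(\omega)$ is within $K^jb^j$ of a point $\Gamma(s)$ of the $j$-curve of $\zeta'$, with $|s|\le d:=2K^j2^{-l}$. Here $d$ and $d^22^l$ are at most $2^{-0.85n}$. By \eqref{fold1} for $\zeta'$,
\[
|X_k(\omega)-\zeta_k'|\le2^{-0.8n}\qquad(1\le k\le N).
\]
Put $d_k=|\det(X_k'(\omega),w_k')|$. Both vectors have norm at most $C2^l$. They evolve by matrices that differ by at most $2\cdot2^{-0.8n}$, except that $e_1$ is added to the first at each step. Hence
\[
d_{k+1}\le b^2d_k+C2^{-0.8n}4^l,
\]
and $d_N\le C2^{-0.8n}4^l$. With Step 2, this shows that the pairs $(\sigma(\omega),\sigma'(\omega))$ and $(\zeta_N',\pm w_N')$ are $C2^{-0.8n}$-close in position and direction, for one choice of sign.

\smallskip
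{\bf Step 4: conclusion.} Let $v_k$ be the $T_a$-orbit of $\sigma'(\omega)/|\sigma'(\omega)|$. Since $n-N\le2\kappa n$, Step 3 gives
\[
\bigl|\,|v_{k-N}|-|w_k'|/|w_N'|\,\bigr|\le2^{-0.7n}\qquad(N\le k\le n).
\]
As $\zeta'$ violates (E$_n$), there is $i\in[N,n-1]$ with $|w_n'|<2^{0.9(n-i)-\eta'n}|w_i'|$. By (G), $|w_i'|/|w_N'|\ge c_12^{-\eta n}$, so the error $2^{-0.7n}$ is negligible. We obtain
\[
|v_{n-N}|\le4\cdot2^{0.9(n-i)-\eta'n}|v_{i-N}|\le2^{0.9(n-i)-6LJ}|v_{i-N}| .
\]
This is \eqref{drop} with $m=n-N$. By Proposition~\ref{ld} for $a\in\A_{n-1}$, such $\omega$ fill a proportion at most $B_\delta2^{5\theta n-\gamma J}$ of $I'$. Finally $\gamma J\ge16\theta n-1$, by the choice of $\theta$.
\end{proof}

\vskip.3in\noindent
{\bf Part II: Thermodynamics of the Attractor.}

\section{Hyperbolicity of Invariant Measures}\label{hyperbolicity}

From now on $a\in\A$. We extend $T|D$ to a $C^\infty$ diffeomorphism of the sphere, so that the general theory of surface diffeomorphisms applies. The continuation of $\alpha$ is a saddle fixed point, which we denote by $\hat\alpha$.

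\begin{proposition}\label{exponents}
Every ergodic measure $\mu$ on $\Omega$ has $\lambda(\mu)\ge\lambda_0$. Its other exponent is $2\log b-\lambda(\mu)<0$.
\end{proposition}

\begin{proof}
Suppose first that $\lambda(\mu)<0$. Then $\mu$ is carried by an attracting cycle $O$ \cite{Ka}. We claim that for $J=1,2,4,\dots$ there is a pair on $O$ with $|v_{-i}|\le C_1|v|$ for all $i\le J$. This contradicts $\lambda(\mu)<0$.

For $J=1$ take the image of $e_1$ at a point of $O$ with $|x|\ge1/10$. Given such a pair for $J$, its orbit has a terminal return, since otherwise \eqref{back} would give a positive exponent. So some $z\in O$ lies within $2\rho^J$ of a $J$-critical point $\zeta$. By \eqref{pliss}, $\zeta$ has a hyperbolic time $k\in[2J+1,4J]$. The vectors $DT^{i-1}(z_1)e_1$, $i\le k$, differ from $w_i$ by at most $K^J\rho^J$. The one at time $k$ is therefore a pair of the required kind for $2J$.

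So $\lambda(\mu)\ge0$. Take a typical point and $v\in E^u$. Then $2^{-i}|v_{-i}|\to0$, and at the time where this sequence is largest we get an $\infty$-admissible pair. It has no terminal return, as its exponent is nonnegative. Now \eqref{back} gives $\lambda(\mu)\ge\lambda_0$.
\end{proof}

\begin{lemma}\label{arc}
The unstable manifold of any cycle contains an analytic arc $\sigma$ whose tangent pairs are $\infty$-admissible. On this arc
\[
\Leb\{s:|v_m|\le2^{0.89m}|v_0|\}\to0\qquad\text{as }m\to\infty.
\]
\end{lemma}

\begin{proof}
Take a short unstable arc at a point of the cycle where $|v_{-i}|\le|v|$ for all $i\ge0$. Apply Proposition~\ref{ld} with $J=\lfloor m/(1000L)\rfloor$.
\end{proof}

\begin{proposition}\label{class}
Every ergodic measure on $\Omega$ is homoclinically related to $\hat\alpha$.
\end{proposition}

\begin{proof}
Every ergodic hyperbolic measure is homoclinically related to a saddle cycle, and the relation is transitive \cite{Ka,BCS1}. So it suffices to treat a cycle $O$. The sizes obtained below depend only on $f$.

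{\bf Stable manifolds.} Choose $z\in O$ and $v\in E^u$ with $|v_k|\ge|v|$ for all $k\ge0$. The set $\Omega$ lies in a small neighborhood of the core, and $f^2$ maps the endpoints of the core into its interior. Replacing $z$ by $z_2$ if necessary, we may assume that $x$ lies in a fixed compact interval $I_1$ inside the open core, and that $|v_k|\ge|v|/25$ for all $k\ge0$.

By Lemma~\ref{linear}, the unit stable vector $e$ at $z$ is within $Kb$ of the vertical. The lemma also shows that a vector $F$ at time $i$ splits as $F^s+F^u$ with
\[
|DT^kF^s|\le K^{i+1}(20b^2)^k|F|\quad(k\ge0),\qquad|DT^{-k}F^u|\le K^{i+1}|F|\quad(0\le k\le i).
\]
Let $F_i=-(\Delta_i^x)^2e_1$, regarded as a vector at time $i+1$. The equations
\[
\Delta_k=s\,DT^ke+\sum_{i<k}DT^{k-i-1}F_i^s-\sum_{i\ge k}DT^{k-i-1}F_i^u
\]
define a contraction on a ball of fixed small radius in the norm $\sup_kK^{2k}|\Delta_k|$, for complex $s$ in a disc of fixed small radius. The fixed point gives orbits $z_k+\Delta_k$ asymptotic to that of $z$. So $W^s(z)$ contains a nearly vertical curve through $z$ that crosses the strip $|y|\le2b$. The same is true of $W^s(\hat\alpha)$.

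The inverse branch $\sqrt{a^*-x}$ contracts a neighborhood of $I_1$ diffeomorphically towards $\alpha$. So for $(a,b)$ near $(a^*,0)$, $W^u(\hat\alpha)$ contains a nearly horizontal graph over a neighborhood of $I_1$. It meets $W^s(O)$ transversally.

{\bf Unstable manifolds.} Let $\sigma\subset W^u(O)$ be as in Lemma~\ref{arc}. For large $m$ take $s_0$ with $|v_m|>2^{0.89m}|v_0|$, and let $k\le m$ maximize $2^{-0.8k}|v_k|$. Then $k$ is large, and $|v_i|\le2^{-0.8(k-i)}|v_k|$ for $i\le k$. Apply Lemma~\ref{perturb} to $\Delta_0=\sigma(s_0+s/|v_k|)-\sigma(s_0)$, for complex $|s|\le c_3$. The quadratic part of $\Delta_0$ contributes $O(2^{1.1i-1.6k})$ at time $i$, which is negligible. We obtain
\[
T^k\sigma(s_0+s/|v_k|)=z_k+s\,v_k/|v_k|+O(c_3^2),
\]
and the curve is bounded at time $k-1$. By Cauchy's estimate, $W^u(O)$ contains a curve of length at least $c_3/2$ and slope at most $Cb$.

The two points $\pm\sqrt{a^*+\alpha}$ lie in the core and are mapped by $f^2$ to $\alpha$. Only one of them is postcritical. The preimages of the other are dense in $[-\ell,\ell]$, and their orbits miss $0$. By compactness, every interval of length $c_3/4$ contains a subinterval that is mapped diffeomorphically onto a fixed neighborhood of $\alpha$ in bounded time. So for $(a,b)$ near $(a^*,0)$, an iterate of our curve crosses $W^s(\hat\alpha)$ transversally.
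\end{proof}

\section{The Pressure Gap}\label{gap}

In this section $T$ and $t\in\mathbb R$ are fixed and $J=\infty$. The constants $B$ may now depend on $T$, on $t$ and on the other fixed data of each statement. For a segment in $\Seg_m$, let $m_R$ be the total length of its bound periods that are longer than $R$.

\begin{proposition}\label{gapprop}
For all $\varepsilon,r'>0$ there are $R$ and $B$ such that, with $r'$-cells,
\[
Z_t(\{\text{segments in }\Seg_m\text{ with }m_R\ge q\})\le B\,2^{(P(t)+3\varepsilon)m-h_0q/2}
\]
for all $m\ge1$ and $q\ge0$.
\end{proposition}

\begin{proof}
{\bf Step 1: a first bound.} We show that there is $B_0$ with the following property. For every $R\ge1$, if the weights are multiplied by $2^{-B_0m_R}$, then the partition sum of $\Seg_m$ is at most $B_R2^{(P(t)+\varepsilon)m}$.

Let $\phi_N=\frac1N\log\|DT^N\|$, a continuous function on $D$. Write $S_m\phi_N$ for its Birkhoff sum.

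For $t\le0$ we use $\log(|v_m|/|v_0|)\le S_m\phi_N+O_N(1)$. The integrals $\int\phi_N\,d\mu$ decrease to $\lambda(\mu)$ along $N=2^k$, and entropy is upper semicontinuous \cite{N}. So the topological pressure of $-t\phi_N$ tends to $P(t)$ along this sequence. The claim holds with $B_0=0$.

Let $t>0$. The topological pressure of $-t\phi_N$ is at most $P(t)$, since $\int\phi_N\,d\mu\ge\lambda(\mu)$. For a block $[i,i+N]\subset[0,m]$, let $p(i)$ be the largest length of a bound period that meets it, or $1$ if there is none. Compare with the nearest free times and use \eqref{back}. This gives $|v_k|\ge B_\delta^{-1}25^{-p(i)}|v_i|$ for $k$ in the block. We also have $|v_k|\ge(b^2/5)^N|v_i|$. By Lemma~\ref{linear},
\[
\log\|DT^N(z_i)\|-\log(|v_{i+N}|/|v_i|)\le B_1\min\{p(i),N\},
\]
where $B_1$ depends only on $T$. A bound period of length $p$ meets at most $N+p+1$ blocks, and $(N+p+1)\min\{p,N\}\le3pN$. Sum over $i$ and divide by $N$:
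\[
\log(|v_m|/|v_0|)\ge S_m\phi_N-B_1(mR/N+3m_R)-O_N(1).
\]
Take $B_0=3tB_1$, and choose $N$ with $tB_1R/N<\varepsilon/2$. The claim follows.

\smallskip
{\bf Step 2: the cost of a bound period.} By (B1), a bound period of length $p$ has weight at most $2^{-0.4tp}$ if $t\ge0$, and at most $2^{-0.6tp}$ if $t\le0$. By Statement 2 of Lemma~\ref{free}, both are at most $2^{(P(t)-h_0)p}$. Since $\theta\le h_0/4$, Corollary~\ref{count} shows that the bound periods of length $p$ have
\begin{equation}\label{cost}
Z_t\le B2^{(P(t)-3h_0/4)p}.
\end{equation}

\smallskip
{\bf Step 3: a choice of scale.} Fix an integer $k>B_0/\varepsilon$. Choose $1=R_0<R_1<\dots<R_k=R$ successively, so that
\begin{equation}\label{scales}
B_{R_i}\sum_{m\ge0}2^{-\varepsilon m}\sum_{p>R_{i+1}}B2^{-h_0p/4}\le\frac12 ,
\end{equation}
with $B$ as in \eqref{cost}. Every segment in $\Seg_m$ has an index $i<k$ with $m_{R_i}-m_{R_{i+1}}\le m/k$. Consider the segments with a given index $i$, and cut them at the bound periods longer than $R_{i+1}$. Multiply their weights by
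\[
2^{-B_0(m_{R_i}-m_{R_{i+1}})}\ 2^{h_0m_{R_{i+1}}/2}\ 2^{-(P(t)+2\varepsilon)m}.
\]
This factor is multiplicative over the pieces. Estimate the long bound periods by \eqref{cost}, and the pieces between them by Step 1 with $R_i$. By \eqref{scales}, a piece together with the long period that follows it contributes at most $1/2$. So the modified partition sum is bounded independently of $m$. If $m_R\ge q$, the factor is at least $2^{h_0q/2-(P(t)+3\varepsilon)m}$. Summing over $i$ completes the proof.
\end{proof}

We now pass from segments to measures. Put $\chi=\lambda_0/2$ and
\[
\Phi(z)=\sup_{k\ge0}2^{\chi k}\|DT^{-k}|E^u(z)\| .
\]

\begin{proposition}\label{tight}
For every $Q\in(0,1)$ there are $\varepsilon>0$ and $B_*$ such that every ergodic $\mu$ with $h_\mu(T)-t\lambda(\mu)>P(t)-\varepsilon$ satisfies $\mu\{\Phi>B_*\}\le Q$.
\end{proposition}

\begin{proof}
Choose $\varepsilon$ with $(6+|t|)\varepsilon<h_0Q/2$. Since $T$ is $C^\infty$, it is asymptotically $h$-expansive \cite{Bu}. Thus there is $r'$ such that, for every $r''>0$, each $r'$-cell of length $m$ is covered by $B(r'')2^{\varepsilon m}$ $r''$-cells. Take $R$ from Proposition~\ref{gapprop}. These choices do not depend on $\mu$.

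Let $\mu$ be as in the statement, with entropy $h$ and exponent $\lambda>\chi$. The set $\{\Phi=1\}$ has positive measure, because almost every orbit meets it. By the theorems of Brin--Katok \cite{BK} and Oseledets, there are $r''>0$ and a subset $E\subset\{\Phi=1\}$ of positive measure on which, uniformly for large $m$, the following two statements hold. The Bowen ball of length $m$ and radius $r''$ has measure at most $2^{-(h-\varepsilon)m}$. The unit vector $v\in E^u$ satisfies $|\log|v_m|-\lambda m|\le\varepsilon m$. These pairs are $\infty$-admissible and have no terminal return.

Let $E_m\subset E$ be the set of points for which $m$ is free and $m_R\ge Qm$. Their segments have weight at least $2^{-(t\lambda+|t|\varepsilon)m}$. So Proposition~\ref{gapprop} bounds the number of $r'$-cells needed to cover $E_m$. Passing to $r''$-cells, we find that the outer measure of $E_m$ is at most a constant times
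\[
2^{(P(t)-h+t\lambda+(5+|t|)\varepsilon-h_0Q/2)m}\le2^{((6+|t|)\varepsilon-h_0Q/2)m}.
\]
This is summable. So for almost every $z\in E$ we have $m_R<Qm$ at all large free times $m$.

A time $i\ge0$ outside the bound periods longer than $R$ is followed within $R$ steps by a free time. By \eqref{back} and $\Phi(z)=1$, it has $\Phi(z_i)\le B_*:=5^RB_\delta$. Birkhoff's theorem, applied along the free times, gives $\mu\{\Phi>B_*\}\le Q$.
\end{proof}

\section{Equilibrium Measures for the Potentials $-t\log J^u$}\label{equilibrium}

\subsection{Strong positive recurrence}
We recall what we need from \cite{BCS3}. A \emph{$(\chi,\varepsilon)$-Pesin block} is a set $\Lambda$ with splittings $E^s\oplus E^u$ along its orbits such that, for some $B$ and all $z\in\Lambda$, $n\in\mathbb Z$ and $k\ge0$,
\[
\max\{\|DT^k|E^s(z_n)\|,\ \|DT^{-k}|E^u(z_n)\|\}\le B2^{-\chi k+\varepsilon|n|}.
\]
Let $X$ be a Borel homoclinic class. A potential $\varphi$ is \emph{strongly positively recurrent} on $X$ if there is $\chi>0$ with the following property. For each $\varepsilon>0$, some Borel $(\chi,\varepsilon)$-Pesin block has measure bounded away from zero for all ergodic measures on $X$ for which $h_\mu+\int\varphi\,d\mu$ is close enough to its supremum.

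\begin{proposition}[{\cite[Theorem G]{BCS3}}]\label{bcs}
Let $X$ be a Borel homoclinic class of period one of a smooth diffeomorphism of a closed manifold. Let $\varphi$ be a quasi-H\"older potential, for instance a multiple of $\log J^u$, that is strongly positively recurrent on $X$. Then:
\begin{enumerate}
\item[1.] $\varphi$ has a unique equilibrium measure on $X$;
\item[2.] this measure is Bernoulli, and H\"older observables have exponential decay of correlations and satisfy the almost sure invariance principle;
\item[3.] for every quasi-H\"older $\psi$ of small enough supremum norm, the pressure of $\varphi+s\psi$ on $X$ is real analytic in $s\in(-1,1)$.
\end{enumerate}
\end{proposition}

Let $X$ be the Borel homoclinic class of $\hat\alpha$. It has period one. By Proposition~\ref{class}, its invariant measures are exactly those on $\Omega$.

\begin{theorem}\label{spr}
For $a\in\A$ and every $t\in\mathbb R$, the potential $\varphi_t$ is strongly positively recurrent on $X$.
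\end{theorem}

\begin{proof}
We have $\Phi(Tz)=\max\{1,2^\chi\Phi(z)/J^u(z)\}$. So $|\log\Phi\circ T-\log\Phi|\le B_2$ for some $B_2\ge2$. Given $\varepsilon\in(0,1)$, apply Proposition~\ref{tight} with $Q=\varepsilon/(4B_2)$, and let $\mu$ be an ergodic measure to which it applies.

Use the maximal ergodic inequality for $T$ and for $T^{-1}$. Outside a set of $\mu$-measure at most $1/2$, the proportion of times with $\Phi>B_*$ is at most $\varepsilon/B_2$ in every interval $[0,n]$ and $[-n,0]$. For such a point, each $n\in\mathbb Z$ is within $\varepsilon(|n|+1)/B_2$ of a time with $\Phi\le B_*$. Hence
\begin{equation}\label{temper}
\Phi(z_n)\le2B_*2^{\varepsilon|n|}\qquad(n\in\mathbb Z).
\end{equation}
Let $\Lambda$ be the set of Oseledets regular points of $\Omega$ satisfying \eqref{temper}. It does not depend on $\mu$, and $\mu(\Lambda)\ge1/2$.

On $\Lambda$, \eqref{temper} is the required bound on $E^u$. It also gives, for $v\in E^u(z_n)$,
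\[
|v_k|\ge|v|/\Phi(z_{n+k})\ge(2B_*)^{-1}2^{-\varepsilon|n|}2^{-k}|v|.
\]
By Lemma~\ref{linear}, $\|DT^k|E^s(z_n)\|\le B2^{2\varepsilon|n|}(20b^2)^k$. So $\Lambda$ is a $(\chi,2\varepsilon)$-Pesin block.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{main}
For every $\varepsilon>0$ there are an interval $I_0\subset(2-\varepsilon,2)$, a rectangle $D$ and numbers $b_0,\lambda_0>0$ with the following property. For each $0<b<b_0$ and either sign in the definition of $T$, there is a Borel set $\A\subset I_0$ with $\Leb(\A)\ge(1-\varepsilon)\Leb(I_0)$ such that, for every $a\in\A$:
\begin{enumerate}
\item[1.] $T(D)\subset\operatorname{int}D$, and all ergodic measures on the attractor $\Omega$ are hyperbolic, have $\lambda(\mu)\ge\lambda_0$, and are homoclinically related;
\item[2.] for every $t\in\mathbb R$ there is a unique equilibrium measure $\mu_t$ for $\varphi_t$, among all invariant Borel probability measures on $\Omega$;
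\item[3.] $\mu_t$ is Bernoulli, and for H\"older observables it has exponential decay of correlations and satisfies the central limit theorem;
\item[4.] $P$ is real analytic and strictly convex on $\mathbb R$;
\item[5.] $P(1)=0$, and $\mu_1$ is the unique SRB measure on $\Omega$.
\end{enumerate}
\end{theorem}

\begin{proof}
The set $\A$ is given by Theorem~\ref{measure}. Statement 1 is Propositions~\ref{exponents} and~\ref{class}. Statements 2 and 3 follow from Theorem~\ref{spr} and Proposition~\ref{bcs}. So does analyticity, since $\log J^u$ is bounded. The function $P$ is convex, and it is not affine, by Statement 2 of Lemma~\ref{free}. Being analytic, it is strictly convex.

Ruelle's inequality gives $P(1)\le0$. Suppose $P(1)<0$, and take an arc as in Lemma~\ref{arc}. Use \eqref{yom} with a loss less than $|P(1)|/2$ in place of $\theta$. Use Proposition~\ref{gapprop} at the corresponding scale, with $q=0$ and a small $\varepsilon$. Together they show that the measure of the set of points for which $m$ is free is summable in $m$. So almost every point of the arc has a terminal return, and hence $|v_m|\to0$. This contradicts Lemma~\ref{arc}. Thus $P(1)=0$. The equilibrium measures for $\varphi_1$ are then those satisfying Pesin's entropy formula, which are the SRB measures \cite{LY}.
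\end{proof}

Let $\lambda_{\inf}$ and $\lambda_{\sup}$ be the infimum and the supremum of $\lambda(\mu)$ over invariant measures on $\Omega$.

\begin{corollary}
For $a\in\A$, the map $t\mapsto\lambda(\mu_t)$ is a real analytic decreasing bijection from $\mathbb R$ onto $(\lambda_{\inf},\lambda_{\sup})$. Among the invariant measures with exponent $\lambda(\mu_t)$, the measure $\mu_t$ is the only one of largest entropy.
\end{corollary}

\begin{proof}
By \eqref{sup}, $P'(t)=-\lambda(\mu_t)$. Since entropy is bounded, $-P'(t)$ tends to $\lambda_{\inf}$ as $t\to+\infty$ and to $\lambda_{\sup}$ as $t\to-\infty$. Strict convexity gives the first claim, and the uniqueness of $\mu_t$ gives the second.
\end{proof}

\begin{thebibliography}{BCS22b}

\bibitem[BC91]{BC} M. Benedicks and L. Carleson, \emph{The dynamics of the H\'enon map}, Ann. of Math. 133 (1991).

\bibitem[BY93]{BY1} M. Benedicks and L.-S. Young, \emph{Sinai--Bowen--Ruelle measures for certain H\'enon maps}, Invent. Math. 112 (1993).

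\bibitem[BY00]{BY2} M. Benedicks and L.-S. Young, \emph{Markov extensions and decay of correlations for certain H\'enon maps}, Ast\'erisque 261 (2000).

\bibitem[Ber19]{Be} P. Berger, \emph{Properties of the maximal entropy measure and geometry of H\'enon attractors}, Ast\'erisque 410 (2019); arXiv:1202.2822.

\bibitem[BK83]{BK} M. Brin and A. Katok, \emph{On local entropy}, Lecture Notes in Math. 1007, Springer, 1983.

\bibitem[Buz97]{Bu} J. Buzzi, \emph{Intrinsic ergodicity of smooth interval maps}, Israel J. Math. 100 (1997).

\bibitem[BCS22a]{BCS1} J. Buzzi, S. Crovisier and O. Sarig, \emph{Measures of maximal entropy for surface diffeomorphisms}, Ann. of Math. 195 (2022).

\bibitem[BCS22b]{BCS2} J. Buzzi, S. Crovisier and O. Sarig, \emph{Continuity properties of Lyapunov exponents for surface diffeomorphisms}, Invent. Math. 230 (2022).

\bibitem[BCS25]{BCS3} J. Buzzi, S. Crovisier and O. Sarig, \emph{Strong positive recurrence and exponential mixing for diffeomorphisms}, arXiv:2501.07455.

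\bibitem[CRL13]{CR} D. Coronel and J. Rivera-Letelier, \emph{Low-temperature phase transitions in the quadratic family}, Adv. Math. 248 (2013).

\bibitem[dMvS93]{dMvS} W. de Melo and S. van Strien, \emph{One-dimensional dynamics}, Springer, 1993.

\bibitem[Gro87]{Gr} M. Gromov, \emph{Entropy, homology and semialgebraic geometry}, Ast\'erisque 145--146 (1987).

\bibitem[IT10]{IT} G. Iommi and M. Todd, \emph{Natural equilibrium states for multimodal maps}, Comm. Math. Phys. 300 (2010).

\bibitem[Kat80]{Ka} A. Katok, \emph{Lyapunov exponents, entropy and periodic orbits for diffeomorphisms}, Publ. Math. IH\'ES 51 (1980).

\bibitem[Led81]{Le} F. Ledrappier, \emph{Some properties of absolutely continuous invariant measures on an interval}, Ergodic Theory Dynam. Systems 1 (1981).

\bibitem[LY85]{LY} F. Ledrappier and L.-S. Young, \emph{The metric entropy of diffeomorphisms I}, Ann. of Math. 122 (1985).

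\bibitem[LuY26]{LuY} C. Luo and D. Yang, \emph{Strong positive recurrence for potential and exponential mixing of equilibrium states of surface diffeomorphisms}, arXiv:2602.04275.

\bibitem[MS03]{MS} N. Makarov and S. Smirnov, \emph{On thermodynamics of rational maps II: non-recurrent maps}, J. London Math. Soc. 67 (2003).

\bibitem[MV93]{MV} L. Mora and M. Viana, \emph{Abundance of strange attractors}, Acta Math. 171 (1993).

\bibitem[New89]{N} S. Newhouse, \emph{Continuity properties of entropy}, Ann. of Math. 129 (1989).

\bibitem[PS08]{PS} Ya. Pesin and S. Senti, \emph{Equilibrium measures for maps with inducing schemes}, J. Mod. Dyn. 2 (2008).

\bibitem[PSZ16]{PSZ} Ya. Pesin, S. Senti and K. Zhang, \emph{Thermodynamics of towers of hyperbolic type}, Trans. Amer. Math. Soc. 368 (2016).

\bibitem[PRL19]{PR} F. Przytycki and J. Rivera-Letelier, \emph{Geometric pressure for multimodal maps of the interval}, Mem. Amer. Math. Soc. 259 (2019).

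\bibitem[PRH07]{PRH} E. Pujals and F. Rodriguez Hertz, \emph{Critical points for surface diffeomorphisms}, J. Mod. Dyn. 1 (2007).

\bibitem[ST16]{ST} S. Senti and H. Takahasi, \emph{Equilibrium measures for the H\'enon map at the first bifurcation: uniqueness and geometric/statistical properties}, Ergodic Theory Dynam. Systems 36 (2016).

\bibitem[Tak16]{Ta} H. Takahasi, \emph{Removal of phase transition of the Chebyshev quadratic and thermodynamics of H\'enon-like maps near the first bifurcation}, arXiv:1603.00591.

\bibitem[Tsu00]{Ts} M. Tsujii, \emph{A simple proof for monotonicity of entropy in the quadratic family}, Ergodic Theory Dynam. Systems 20 (2000).

\bibitem[WY01]{WY} Q. Wang and L.-S. Young, \emph{Strange attractors with one direction of instability}, Comm. Math. Phys. 218 (2001).

\bibitem[Yom87]{Y} Y. Yomdin, \emph{Volume growth and entropy}, Israel J. Math. 57 (1987).

\end{thebibliography}

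\end{document}
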